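\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Positive energy for hyperbolic solitons]{Positive energy theorem for the\\ hyperbolic Horowitz--Myers solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the static solitons with conformal boundary $AdS_{n-1}\times S^1$ have the least energy among all Riemannian $n$-manifolds with the same asymptotics and scalar curvature at least $-n(n-1)$, for $4\le n\le 7$ and every length of the circle. No symmetry or spin assumption is made.
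\end{abstract}

\maketitle

\section{Introduction}

The hyperbolic Positive Mass Theorem \cite{Wa,CHe,ACG,CD} says that hyperbolic space has the least energy among asymptotically hyperbolic manifolds with scalar curvature $Sc\ge -n(n-1)$. When the conformal infinity contains a circle which bounds a disc in the interior, the ground state is different and in general carries no Killing spinor. Horowitz and Myers \cite{HM} conjectured that for a flat torus at infinity the ground state is the AdS soliton. Brendle and Hung \cite{BH} proved this in dimensions up to $7$.

The AdS soliton has a hyperbolic analogue, obtained by double analytic continuation of a black hole with negatively curved horizon. These static solutions, and the question of a positive energy theorem for them, also go back to \cite{HM}; see \cite[Section 2]{BR}. The argument of \cite{BH} slices along flat directions at infinity until only a surface is left. It does not detect the curvature of the conformal infinity, which here enters at a lower order than the energy. In this paper we prove the positive energy theorem for the hyperbolic family.

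Throughout, $m=n-2$ and $k=n-3$. For $a>r_*=\sqrt{m/n}$ put
$$\mu_a=a^m(a^2-1),\qquad f_a(r)=r^2-1-\mu_ar^{-m}.$$
Given $\beta>0$, let $r_0>r_*$ be the solution of $nr_0-m/r_0=4\pi/\beta$, and let $f=f_{r_0}$. The \emph{soliton} is the complete metric
$$\hat g=\frac{dr^2}{f}+f\,d\tau^2+r^2g_{\HH^m},\qquad r\ge r_0,\quad \tau\in S^1=\RR/\beta\mathbb Z,$$
on $X=\RR^2\times\HH^m$. It has $Sc_{\hat g}=-n(n-1)$, and $rV$ is a static potential whenever $V$ solves $\nabla^2V=Vg_{\HH^m}$ on $\HH^m$. For $\beta=2\pi$ it is $\HH^n$. In general its conformal infinity $S^1\times\HH^m$ is the round $S^{n-1}$ with cone angle $\beta$ along $S^{n-3}$.

Let $\rho$ be the distance to a point of $\HH^m$, and let $\xi(r)$ be a cut-off function which is $0$ near $r_0$ and $1$ for large $r$. The symbol $O_2$ indicates a bound which includes two covariant derivatives.

\begin{definition}\label{asymp}
A connected oriented Riemannian manifold $(M^n,g)$ without boundary is \emph{asymptotic to the soliton} if the complement of a compact set in $M$ is identified with the complement of a compact set in $X$, and there
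$$g-\hat g=\xi(r)\big(r^{2-n}\kappa+r^{-n-2}\kappa_0\,dr^2\big)+O_2\big(r^{-n-\delta}\cosh^{-q}\rho\big)$$
for some $0<\delta<1$ and $q>m$. Here $\kappa$ is a smooth symmetric $2$-tensor and $\kappa_0$ a smooth function on $S^1\times\HH^m$, and both are $O_2(\cosh^{-q}\rho)$.
\end{definition}

Up to a positive constant, the energy of $g$ relative to the soliton is
$$E(V)=\int_{S^1\times\HH^m}\mathfrak m\,V,\qquad \mathfrak m=n\tr\kappa+(n-1)\kappa_0 .$$
The condition $q>m$ is what makes this integral converge. The choice $V=\cosh\rho$ gives the energy for global time translation. Our main result is

\begin{theorem}\label{main}
Let $4\le n\le7$ and $\beta>0$. If $(M^n,g)$ is asymptotic to the soliton and $Sc_g\ge-n(n-1)$, then
$$E(V)\ge0$$
for every positive solution $V$ of $\nabla^2V=Vg_{\HH^m}$. If equality holds for one such $V$, then $Sc_g\equiv-n(n-1)$ and $g$ is static. If in addition $g=\hat g$ on some nonempty open set, then $(M,g)$ is isometric to the soliton.
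\end{theorem}

\begin{corollary}
Let $4\le n\le 7$. A connected oriented manifold with $Sc\ge-n(n-1)$ which agrees with the soliton outside a compact set is isometric to the soliton.
\end{corollary}

The inequality follows from the next two results. They concern \emph{configurations}, which are manifolds with boundary having two ends modelled on a quotient of $\{r\le R\}\subset X$, and satisfying the curvature inequalities of that model strictly; see Definition \ref{config}.

\begin{theorem}\label{comp}
If $Sc_g\ge -n(n-1)$ and $E(V)<0$ for some positive $V$, then a configuration of rank $k$ exists.
\end{theorem}

\begin{theorem}\label{none}
For $4\le n\le7$ there is no configuration of any rank.
\end{theorem}

Theorem \ref{comp} compactifies the horospheres of $\HH^m$ to tori. Reductions of this kind are due to Lohkamp \cite{L}; see \cite{ACG} for hyperbolic ends and \cite{DS} for fibered ends. We also redistribute the mass aspect, as is done for spherical infinity in \cite{CGNP}.

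To prove Theorem \ref{none} we remove the torus directions by weighted minimal slicing \cite{SY}, with free boundary as in \cite{BH}. This leaves a $3$-manifold with a weight $b$. The new point is the last slicing. We use a $\mu$-bubble \cite{G} of mean curvature $k\theta/b$ and minimize over the number $\theta$ as well as over the surface. The second variation in both variables recovers the curvature of $\HH^m$ with the sharp constant. The resulting surface is then excluded by the method of parallel curves, which is also the final step of \cite{BH}.

The restriction $n\le7$ comes from the regularity of minimizing hypersurfaces. We do not know whether the extra hypothesis in the last sentence of Theorem \ref{main} can be dropped.

Section \ref{prelim} contains the definition of configurations and two lemmas. In Section \ref{surf} we prove a sharp inequality on surfaces. Theorem \ref{comp} is proved in Section \ref{compact} and Theorem \ref{none} in Section \ref{slice}. The case of equality is treated in Section \ref{rigid}.

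\section{Manifolds with soliton ends}\label{prelim}

We use horospherical coordinates $g_{\HH^m}=ds^2+e^{2s}|dx|^2$, $x\in\RR^k$. A positive solution $V$ is a sum of two functions of the form $e^s$, in suitable such coordinates. So it suffices to consider $V=e^s$.

For $R>r_0$ let $(D,g_D)$ be the disc $\{r\le R\}$ with metric $dr^2/f+fd\tau^2$. Put
$$H_0=\frac{f'(R)}{2\sqrt{f(R)}}+\frac{m\sqrt{f(R)}}R,\qquad \cA=\int_Dr^k\,dA=\frac\beta m(R^m-r_0^m).$$
Thus $H_0$ is the mean curvature of $\{r=R\}$ in $X$. For $0\le i\le k$ and $T^i=(\RR/L\mathbb Z)^i$, the model end of rank $i$ is $D\times T^i\times(s_0,\infty)$ with
$$\hat g_i=g_D+r^2(ds^2+e^{2s}|dx|^2),\qquad \hat b=re^s .$$
On such an end, $O(e^{-\sigma s})$ denotes a bound which includes all covariant derivatives. We fix $\gamma=m-\frac14$.

For a positive function $b$ on a manifold $N$ with outer conormal $\eta$, let
$$Sc_{b,j}=Sc-2j\frac{\Delta b}b-j(j-1)\frac{|\nabla b|^2}{b^2},\qquad H_{b,j}=H_{\p N}+j\,\p_\eta\log b .$$
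These are the scalar curvature and the boundary mean curvature of the warped product $N\times_bT^j$. With $u=b^{(j+1)/2}$ and $c_j=4j/(j+1)$,
\begin{equation}\label{lin}
Sc_{b,j}=Sc-c_j\frac{\Delta u}u,\qquad H_{b,j}=H_{\p N}+\frac{c_j}2\frac{\p_\eta u}u .
\end{equation}
On the model end, with $b=\hat b$ and $j=k-i$, they equal $-n(n-1)$ and $H_0$.

\begin{definition}\label{config}
Let $0\le i\le k$ and $j=k-i$. A \emph{configuration of rank $i$} is an oriented Riemannian manifold $(N^{i+3},g)$ with boundary, a positive function $b$, and smooth maps $x:N\to T^i$ and $\tau:\p N\to S^1$, with the following properties for some $R$, $L$ and $\sigma>m$.
\begin{enumerate}
\item[(a)] $N$ has no compact component. Outside a compact set it consists of two copies $E_\pm$ of the model end, on which $x$ and $\tau$ are the coordinates, $g=\hat g_i+O(e^{-\sigma s})$, and $\p_r\perp\p N$.
\item[(b)] $Sc_{b,j}>-n(n-1)$, $H_{b,j}\ge H_0$, and $|d\tau|\le f(R)^{-1/2}$.
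\item[(c)] On $E_\pm$ we have $b=C_\pm\hat b\,(1+O(e^{-\gamma s}))$ with $C_\pm>0$. If $j\ge1$, then
$$\lim_{s\to\infty}e^{ms}\int_{D\times T^i}\p_s\log(b/\hat b)\,r^k\,dA\,dx>0 .$$
\item[(d)] If $i=k$, then on $E_\pm$ the metric is diagonal, with coefficients depending only on $r$ and $s$. If $i=0$, then $b=C_\pm\hat b\,(1-\lambda_\pm e^{-ms}+O(e^{-\sigma s}))$ with $\lambda_\pm>0$.
\end{enumerate}
\end{definition}

We write $N_S$ for $N$ with the parts $\{s>S\}$ of both ends removed.

Let $\Sigma$ be a compact hypersurface in a configuration, with unit normal $\nu$, meeting $\p N$ orthogonally. It may have a further boundary piece $\Gamma$. Let $h=H_\Sigma+j\p_\nu\log b$ be its weighted mean curvature. Let
$$Q(\varphi)=\int_\Sigma b^j\big(|\nabla\varphi|^2-(\mathrm{Ric}(\nu,\nu)+|A|^2)\varphi^2\big)-\int_{\Sigma\cap\p N}b^j\,\mathrm{II}_{\p N}(\nu,\nu)\varphi^2,$$
where $\mathrm{Ric}$ and $A$ refer to $\Sigma\times T^j\subset N\times_bT^j$. Finally put
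$$I(U)=\int_\Sigma \big(c_{j+1}|\nabla U|^2+(Sc_\Sigma+n(n-1))U^2\big)+2\int_{\Sigma\cap\p N}(H_{\p\Sigma}-H_0)U^2 .$$

\begin{lemma}\label{stab}
With $U=b^{j/2}\varphi$,
$$2Q(\varphi)\le I(U)-\int_\Sigma\big(Sc^N_{b,j}+n(n-1)+h^2+j(\p_\nu\log b)^2\big)U^2-2j\int_\Gamma U^2\p_\eta\log b .$$
\end{lemma}

\begin{proof}
The Gauss equation gives $2(\mathrm{Ric}(\nu,\nu)+|A|^2)=Sc^N_{b,j}-Sc^\Sigma_{b,j}+h^2+|A|^2$, and $|A|^2\ge j(\p_\nu\log b)^2$. By orthogonality, $\mathrm{II}_{\p N}(\nu,\nu)=H^N_{b,j}-H^\Sigma_{b,j}\ge H_0-H^\Sigma_{b,j}$. With $\psi=\log b$ we have $Sc^\Sigma_{b,j}=Sc_\Sigma-2j\Delta\psi-j(j+1)|\nabla\psi|^2$. After integrating $\Delta\psi$ by parts, the gradient terms are
$$2|\nabla U|^2+2jU\langle\nabla U,\nabla\psi\rangle-\tfrac{j(j+2)}2U^2|\nabla\psi|^2\le c_{j+1}|\nabla U|^2 .$$
The boundary terms containing $\psi$ cancel along $\p N$.
\end{proof}

We shall need the asymptotics of the following operator on $D\times\RR$:
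$$\cL v=\p_s^2v+m\p_sv+r^{1-m}\dv_D(r^{m+1}\nabla v).$$

\begin{lemma}\label{cyl}
Suppose that $v\to0$ as $s\to\infty$, that $\cL v=O(e^{-\sigma s})$, and that $\p_rv=O(e^{-\sigma s})$ along $\p D$, where $\sigma>m$. Then $v=ce^{-ms}+O(e^{-\sigma's})$ for some $c\in\RR$ and $\sigma'>m$.
\end{lemma}

\begin{proof}
Subtracting a function which is $O(e^{-\sigma s})$, we may assume $\p_rv=0$ along $\p D$. The last term of $\cL$ is then self-adjoint in $L^2(D,r^kdA)$; let $-\lambda_1<0$ be its first nonzero eigenvalue. The mean $\bar v(s)$ satisfies $\bar v''+m\bar v'=O(e^{-\sigma s})$, so $\bar v=ce^{-ms}+O(e^{-\sigma s})$. The norm $z(s)$ of $v-\bar v$ satisfies $z''+mz'-\lambda_1z\ge-Ce^{-\sigma s}$ where it is positive. Choose $m<\sigma'\le\sigma$ with $\sigma'(\sigma'-m)<\lambda_1$. The maximum principle gives $z\le C'e^{-\sigma's}$, and elliptic estimates finish the proof.
\end{proof}

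\section{An inequality on surfaces}\label{surf}

\begin{proposition}\label{two}
Let $\Sigma$ be a compact connected oriented surface with Gauss curvature $K$, whose boundary has length at least $\beta\sqrt{f(R)}$. Then there is a positive Lipschitz function $u$ with
\begin{align*}
J(u):={}&\int_\Sigma\Big[\tfrac{m(m+1)}2u^{m-1}(|\nabla u|^2-1)+\big(K+\tfrac{n(n-1)}2\big)u^{m+1}\Big]\\
&+\int_{\p\Sigma}(H_{\p\Sigma}-H_0)u^{m+1}\le-m\cA .
\end{align*}
\end{proposition}

\begin{proof}
Let $d$ be the distance to $\p\Sigma$ and $\ell=\max d$. The integral $\int_a^Rf_a^{-1/2}dr$ tends to $0$ as $a\to R$, and to $\infty$ as $a\to r_*$. Choose $a$ so that it equals $\ell$. Let $u(t)$ be the solution of $u'=-\sqrt{f_a(u)}$ which decreases from $u(0)=R$ to $u(\ell)=a$. Since $mf_a+rf_a'=nr^2-m$, the function $W=u^{m+1}$ satisfies
$$W''=\tfrac{m(m+1)}2u^{m-1}(u'^2-1)+\tfrac{n(n-1)}2W,\qquad W'\le0,\qquad W'(\ell)=0 .$$
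We use the test function $u(d)$.

Let $l(t)$ be the length of $\{d=t\}$ and $G(t)=\int_{\{d\le t\}}K+\int_{\p\Sigma}H_{\p\Sigma}$. By the Fiala--Hartman theorem \cite{H}, \cite[Chapter 4]{SST}, $l$ agrees almost everywhere with the sum of an absolutely continuous function and a nonincreasing function, and $l'(t)\le2\pi\chi(\{d\le t\})-G(t)$ for almost every $t<\ell$. Each component of $\{d\le t\}$ has at least two boundary circles, so $dl\le-G\,dt$ as measures. Also $G(\ell)=2\pi\chi(\Sigma)\le2\pi$. Hence
\begin{align*}
\int_\Sigma KW+\int_{\p\Sigma}H_{\p\Sigma}W&=W(\ell)G(\ell)-\int_0^\ell W'G\,dt\\
&\le2\pi W(\ell)-W'(0)l(0)-\int_0^\ell W''l\,dt .
\end{align*}
By the coarea formula it follows that
\begin{equation}\label{Jbound}
J\le2\pi a^{m+1}+l(0)R^m\big((m+1)\sqrt{f_a(R)}-RH_0\big).
\end{equation}
Using $\sqrt{f_af}\le\frac12(f_a+f)$ we find
$$\sqrt{f(R)}\,R^m\big((m+1)\sqrt{f_a(R)}-RH_0\big)\le-R^m-\tfrac12\mu_{r_0}-\tfrac{m+1}2\mu_a .$$
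The right side is negative, because $\mu_a,\mu_{r_0}\ge-\frac2nr_*^m$. So we may replace $l(0)$ by $\beta\sqrt{f(R)}$ in \eqref{Jbound}, and
$$J\le2\pi a^{m+1}-\beta\big(R^m+\tfrac12\mu_{r_0}+\tfrac{m+1}2\mu_a\big).$$
The derivative of the right side in $a$ is $(m+1)a^m\big(2\pi-\frac\beta2(na-m/a)\big)$. Its maximum is therefore attained at $a=r_0$, where its value is $-\beta(R^m-r_0^m)=-m\cA$.
\end{proof}

\section{The compactification}\label{compact}

In this section we prove Theorem \ref{comp}. Assume $Sc_g\ge-n(n-1)$ and $E(e^s)<0$. The construction has two steps.
\begin{itemize}
\item Step 1. We make the metric periodic in $x$ and the scalar curvature inequality strict, keeping the energy negative.
\item Step 2. We make the mean curvature of $\{r=R\}$ larger than $H_0$ at every point. The remaining negative energy closes the cusp by a totally geodesic neck, across which we double.
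\end{itemize}

We begin with some formulas. Write $\hat g=dt^2+G_t$, with $\p_t=\sqrt f\p_r$. The level sets have shape operator $A=\mathrm{Id}+O(r^{-2})$. For a variation of $G_t$ given by an endomorphism $e$, with primes denoting $\p_t$,
\begin{equation}\label{var}
\dot H=\tfrac12\tr e',\qquad \dot{Sc}=\dot{Sc}_{G_t}-\tr e''-H\tr e'-\tr(Ae').
\end{equation}
A variation $e_0\,dt^2$ gives $\dot H=-\frac12He_0$ and, to leading order, $\dot{Sc}=(n-1)(e_0'+ne_0)$. Consequently every metric as in Definition \ref{asymp} satisfies
\begin{equation}\label{exp}
\begin{split}
Sc+n(n-1)&=O(r^{-n-\delta}\cosh^{-q}\rho),\\
H_{\{r=R\}}&=H_0-\tfrac12R^{-n}\mathfrak m+O(R^{-n-\delta}\cosh^{-q}\rho).
\end{split}
\end{equation}
For $\tilde g=(1+v)^{4/(n-2)}g$, the convexity of $(1+v)^{(n+2)/(n-2)}$ gives
\begin{equation}\label{conf}
\begin{split}
(1+v)^{\frac{n+2}{n-2}}\big(Sc_{\tilde g}+n(n-1)\big)\ge{}&\tfrac{4(n-1)}{n-2}(-\Delta_g v+nv)\\
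&+(1+v)\big(Sc_g+n(n-1)\big).
\end{split}
\end{equation}
On the soliton $|\nabla r|^2=f$ and $\Delta r=nr-m/r$, so
$$(-\Delta+n)r^{-n}=r^{-n-2}\big[n(n+1)(1+\mu_{r_0}r^{-m})-nm\big].$$
Since $1+\mu_{r_0}r^{-m}\ge\min(1,r_0^2)>m/n$, the infimum of the bracket exceeds $m$. Fix $m<\sigma<\sigma_0<q$ such that $\lambda=\sigma_0(\sigma_0-k)$ is less than this infimum. Then $\phi=r^{-n}-\epsilon_0r^{-n-\delta}$, with $\epsilon_0>0$ small, is positive and has the following property: for some $c>0$ and every positive function $\omega$ on $\HH^m$,
\begin{equation}\label{super}
\Delta_{\HH^m}\omega\le\lambda\omega\quad\Longrightarrow\quad(-\Delta_{\hat g}+n)(\phi\omega)\ge c\,r^{-\delta}\phi\omega .
\end{equation}
This applies in particular to $\omega=\cosh^{-\sigma_0}\rho$. We also fix a smooth concave nondecreasing function $\Theta$ which is the identity on $[0,\frac12]$ and constant on $[1,\infty)$.

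\begin{proof}[Proof of Step 1]
Let $\chi$ be a cut-off function of $\rho$ which is $1$ for $\rho\le\rho_1$ and $0$ for $\rho\ge\rho_1+1$. Replace $g$ by $\hat g+\chi(g-\hat g)$. For large $L$ the support of $\chi$ embeds in $Y=\HH^m/L\mathbb Z^k$. We obtain a manifold $(M_1,g_1)$ which agrees with $\RR^2\times Y$ outside a compact set. The map $x$ to $T^k$ extends over $M_1$, since it lifts to $\RR^k$ near that set.

Let $\omega_0$ be the sum of the translates of $\cosh^{-\sigma_0}\rho$ under $L\mathbb Z^k$. The integral $\int_Y\omega_0e^s=\int_{\HH^m}e^s\cosh^{-\sigma_0}\rho$ is finite. Moreover $\omega_0=O(e^{-\sigma_0s})$ as $s\to\infty$, and $\omega_0\to0$ as $s\to-\infty$. The function $\omega_1=\Theta(e^{-\sigma s})$ satisfies $\Delta\omega_1\le\sigma(\sigma-k)\omega_1$, and $\omega_0/\omega_1\to0$ at both ends of $Y$. Add a small multiple of $\omega_1$ to $\omega_0$, and then cut off $\omega_0$ where $|s|$ is very large. This gives a function $\omega$ on $Y$ with
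$$\Delta\omega\le\lambda\omega,\qquad|\nabla\omega|+|\nabla^2\omega|\le C\omega,\qquad\int_Y\omega e^s\le C,$$
where $C$ is independent of $\rho_1$ and $L$. We have $\omega\ge\cosh^{-\sigma_0}\rho$ on the support of $\chi$. Also $\omega$ is constant for $s\ll0$, and is a multiple of $e^{-\sigma s}$ for $s\gg0$.

The conclusion of \eqref{super} holds for $g_1$, with $c/2$ in place of $c$, outside a compact set which does not depend on $\rho_1$ or $L$. Fix $\Lambda$ with $\Lambda\phi\cosh^{-\sigma_0}\rho>1$ on the corresponding compact subset of $X$. Put $w=\Theta(\Lambda\phi\omega)$, extended by a constant. By concavity, $(-\Delta_{g_1}+n)w\ge c'r^{-\delta}w$ on $M_1$, with $c'>0$ independent of $\rho_1$ and $L$.

Let $g_2=(1+\epsilon_1w)^{4/(n-2)}g_1$. By \eqref{exp},
\begin{equation}\label{H2}
H_{\{r=R\}}(g_2)=H_0+R^{-n}\big(\Xi+O(R^{-\delta}\omega)\big),\qquad\Xi=-\tfrac12\chi\mathfrak m-C_n\Lambda\epsilon_1\omega .
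\end{equation}
Fix $\epsilon_1>0$ so small that $\int_{S^1\times Y}\Xi e^s>0$ for all large $\rho_1$. The negative part of $Sc_{g_1}+n(n-1)$ is supported in $\rho_1\le\rho\le\rho_1+1$ and is $O(r^{-n-\delta}\cosh^{-q}\rho)$. As $q>\sigma_0$, \eqref{conf} shows that for large $\rho_1$
\begin{equation}\label{slack}
Sc_{g_2}+n(n-1)\ge c''r^{-\delta}w>0 .
\end{equation}
Here $r$ is extended to a positive function on $M_1$. We now fix $\rho_1$, $L$ and $\omega$. Note that $w$ is comparable to $r^{-n}\omega$.
\end{proof}

\begin{proof}[Proof of Step 2]
Put $F=2m(\epsilon_2\omega-\Xi)$, with $\epsilon_2>0$ so small that $\int Fe^s<0$. Let $\bar F(s)$ be the mean of $F$ over the torus $T_s=S^1\times T^k\times\{s\}$. Then $F-\bar F$ has compact support. We first realize $F$ as a variation of the scalar curvature of $S^1\times Y$.

For the mean part, put
$$\alpha(s)=-\frac1ke^{-ms}\int_s^\infty\bar F(t)e^{mt}dt,\qquad g_\epsilon=\frac{ds^2}{1-\epsilon\alpha}+e^{2s}|dx|^2 .$$
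Then, exactly, $Sc_{g_\epsilon}=-m(m-1)+\epsilon k(\alpha'+m\alpha)=-m(m-1)+\epsilon\bar F$. We have $\alpha=O(e^{-\sigma s})$ as $s\to\infty$. For $s\ll0$ we have $\alpha=\alpha_0+\alpha_1e^{-ms}$, and $\alpha_1>0$ because $\int Fe^s<0$. So for small $\epsilon>0$ the function $1-\epsilon\alpha$ has a simple zero $s_\epsilon\ll0$ and is positive for $s>s_\epsilon$. The metric $g_\epsilon$ doubles smoothly across $s=s_\epsilon$.

For the other part, solve
$$\tfrac2k\Delta_{T_s}^2\psi-2\p_\tau^2\psi=F-\bar F$$
on each $T_s$, with $\psi$ of mean zero. The operator is positive on such functions, so $\psi$ is smooth and compactly supported. Let
$$h_0=-\tfrac2k(\Delta_{T_s}\psi)\,ds^2+ds\otimes d_{T_s}\psi+d_{T_s}\psi\otimes ds .$$
The shape operator of $T_s$ is the projection $\Pi$ to the $x$ directions. Under the variation $h_0$, the lapse changes by $-\frac1k\Delta_{T_s}\psi$. The shape operator changes by the traceless endomorphism $\dot A=\frac1k(\Delta_{T_s}\psi)\Pi-\nabla^2_{T_s}\psi$. Hence the scalar curvature changes by
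$$\tfrac2k\Delta_{T_s}^2\psi-2\tr(\Pi\dot A)=F-\bar F .$$

Now let $R$ be large and $\epsilon=R^{2-n}$. Let $\chi_1\ge0$ be compactly supported on $Y$ and equal to $1$ on the supports of $\chi$ and $h_0$. Let $\zeta$ be a fixed cut-off function on $M_1$ which is supported in the part identified with $\RR^2\times Y$ and is $1$ outside a compact set. On $\{r\le R,\ s\ge s_\epsilon\}$ define
\begin{align*}
h_1&=\Big(r^2-\frac{\epsilon F}{2m^2}\Big)g_\epsilon-r^2g_{\HH^m}+\xi(r)r^2\big(\epsilon h_0+C_1R^{-n}\chi_1d\tau^2\big),\\
g_3&=(1+\epsilon_1w)^{4/(n-2)}(g_1+\zeta h_1).
\end{align*}
Since $h_0(\p_\tau,\p_\tau)=0$ and $\epsilon^2\le R^{-n}$, a constant $C_1$ independent of $R$ makes $|d\tau|\le f(R)^{-1/2}$ on $\{r=R\}$.

Fix $s_*$ so that, for $s\le s_*+1$, the functions $F$ and $\omega$ are constant, $\zeta=1$ and $\chi_1=0$. On $\{s\ge s_*\}$ we have $h_1=O(\epsilon\omega)$, and we apply \eqref{var}. The terms $g_\epsilon$ and $h_0$ change the scalar curvature by $\epsilon r^{-2}F$. The term containing $F$ has $\tr e=-\epsilon F/(2mr^2)$. It changes the scalar curvature by $(2n-4)\tr e=-\epsilon r^{-2}F$, and the mean curvature by $\epsilon F/(2mr^2)$. All other contributions, including the quadratic ones and those involving $\zeta$ and $g_2-\hat g$, are $O(\epsilon r^{-4}\omega)$. Thus
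$$Sc_{g_3}=Sc_{g_2}+O(\epsilon r^{-4}\omega),\qquad H_{\{r=R\}}(g_3)=H_0+R^{-n}\big(\epsilon_2+O(R^{-\delta})\big)\omega,$$
by \eqref{H2}. For $r\le R$ we have $\epsilon r^{-4}\le R^{\delta-2}r^{-n-\delta}$. By \eqref{slack} we conclude, for large $R$, that $Sc_{g_3}>-n(n-1)$ and $H>H_0$ on $\{s\ge s_*\}$.

For $s\le s_*+1$, the metric $g_3$ is a warped product over $D$ whose fibre $g_\epsilon$ has constant scalar curvature. So $Sc_{g_3}$ and $H$ do not depend on $s$ there, and the inequalities persist down to $s_\epsilon$. The double across $s=s_\epsilon$ is smooth. With any $b$ equal to $\hat b$ on the ends, it is a configuration of rank $k$.
\end{proof}

\section{The slicing}\label{slice}

Theorem \ref{none} follows from the two propositions of this section. We use the regularity of minimizing hypersurfaces and $\mu$-bubbles, up to a free boundary, in ambient dimension at most $7$ \cite{Gr,GJ}.

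\begin{proposition}
If $n\le7$ and there is a configuration of rank $i\ge1$, then there is one of rank $i-1$.
\end{proposition}

\begin{proof}
Let $j=k-i$, and write $\p_x=\p/\p x^i$.

\emph{The minimization.} For large $S$, interpolate $(g,b)$ on $S\le s\le S+1$ so that they become $(\hat g_i,C_\pm\hat b)$ for $s\ge S+1$. The decay estimates in (a) and (c) hold uniformly, and $\p_r\perp\p N$ still holds. All areas below are taken with these data and with the weight $b^j$. For $t\in\RR/L\mathbb Z$ let $a_\pm(t)$ be the area of $\{x^i=t,\ S\le s\le S+1\}\subset E_\pm$, and let
$$\Phi_\pm(t)=jC_\pm^je^{mS}\int_{D\times T^{i-1}}\p_s\log(b/\hat b)\big|_{s=S,\,x^i=t}\,r^k\,dA\,dx .$$
By (c), $\Phi_\pm$ has nonnegative mean for large $S$. So there are periodic functions $B_\pm$ with $B_\pm''\le\Phi_\pm$. We take $B_\pm=0$ if $j=0$.

Put $\Gamma_\pm(t)=\{s=S+2,\ x^i=t\}\subset E_\pm$. We minimize
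\begin{equation}\label{func}
\operatorname{Area}(\Sigma)+\sum_\pm(B_\pm-a_\pm)(t_\pm)
\end{equation}
over $t_\pm$ and over integral currents $\Sigma$ whose boundary relative to $\p N$ is $\Gamma_+(t_+)+\Gamma_-(t_-)$. The orientations are those induced by a level set of $x^i$, which is a competitor. The retraction to $N_{S+2}$ does not increase area, so a minimizer $\Sigma_S$ exists. Away from $\Gamma_\pm$ it is smooth, has $h=0$, and meets $\p N$ orthogonally.

\emph{The ends of $\Sigma_S$.} Let $y=e^{-s}$ and $p=k-\frac14$. In the $(x^i,y)$ half-plane consider the convex arches of height $y_*$ whose outer Euclidean unit normal has vertical component $(y/y_*)^p$. They are translates and dilates of a single curve. The product of an arch with $D\times T^{i-1}$ meets $\p N$ orthogonally. In the model its weighted mean curvature is $(p-k)r^{-1}(y/y_*)^p$. The error for our data is $O(y^\gamma)$. So the weighted mean curvature is negative if $y_*\le y_0$, where $y_0$ is small and independent of $S$.

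Dilate an arch about the midpoint of its base, starting from a height less than $e^{-S-2}$. By the maximum principle, $\Sigma_S\cap E_\pm$ misses the region under every arch of height $y_0$ whose open base does not contain $t_\pm$. Hence $|x^i-t_\pm|\le Cy^{p+1}$ on $\Sigma_S\cap E_\pm$.

Thus, far out, $\Sigma_S$ is a minimizing current within distance $Ce^{-ps}$ of $\{x^i=t_\pm\}$, and it projects to that hypersurface with degree one. By the regularity theory \cite{GJ} and Schauder estimates, it is a single graph $x^i=t_\pm+v$ over $s_1\le s\le S+1$, with
\begin{equation}\label{graph}
e^sv=O(e^{-ps}).
\end{equation}
Here $s_1$ and the constants are independent of $S$. Comparison with a level set of $x^i$ now bounds the area on compact sets. So a subsequence converges smoothly on compact sets. Let $\Sigma$ be the union of the noncompact components of the limit. It has multiplicity one.

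If $k\ge2$, then $2p>m$. We claim that for $k=1$ the limit $\Sigma$ satisfies \eqref{graph} with a larger $p$, for which again $2p>m$. In this case $j=0$, and $\p_x$ is a Killing field on the ends by (d). So $\Sigma$ is stationary and stable for all variations which are translations in $x$ outside a compact set. In particular the flux $\int_{\Sigma\cap\{s=S\}}\langle\p_x,\eta\rangle$ vanishes on each end. The minimal surface equation and \eqref{graph} give $\cL v=O(e^{-3s})$, with $\p_rv=0$ along $\p D$. By Lemma \ref{cyl}, $v=ce^{-2s}+O(e^{-\sigma's})$ with $\sigma'>2$. The flux is a nonzero multiple of $c$, so $c=0$, which proves the claim. For $k=1$ we use $\Sigma$ in place of $\Sigma_S$ from now on.

In all cases the induced metric on the graphs is $\hat g_{i-1}+O(e^{-\sigma's})$, where $\sigma'=\min(\sigma,2p)>m$. The free boundary condition gives $\p_rv=0$ along $\p D$, so $\p_r\perp\p\Sigma$.

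\emph{The second variation.} Vary $\Sigma_S$ by the flow of a vector field $Z$ which is tangent to $\p N$ and equals $z_\pm\p_x$ near $\{s\ge S\}\subset E_\pm$, with $z_\pm$ constant. Put $\varphi=\langle Z,\nu\rangle$, $U=b^{j/2}\varphi$ and $\Gamma=\Sigma_S\cap\{s=S\}$. Note that $\int_\Gamma U^2=O(e^{mS})$, and that each of $\sigma'$, $2\gamma$ and $\gamma+p$ exceeds $m$.

The area in $\{s\ge S+1\}$ does not change. In $\{S\le s\le S+1\}$ the data depend on $x^i$ only through terms which are $O(e^{-\gamma S})$. By \eqref{graph}, the second variation of the area there is $z_\pm^2a_\pm''+O(e^{(m-\gamma-p)S})$. The second variation of the area in $N_S$ is
$$Q(\varphi)-\int_\Gamma b^j\varphi\,\p_\eta\varphi+\frac d{dt}\Big|_{t=0}\int_{\Gamma_t}b^j\langle Z,\eta\rangle ,$$
where $\Gamma_t$ is the translate of $\Gamma$. The last term vanishes for data independent of $x^i$. For our data it is $O(e^{(m-\sigma)S}+e^{(m-\gamma-p)S})$. Near $\Gamma$ we have $\varphi=z_\pm\hat b(1+O(e^{-\sigma's}))$, and therefore
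$$\int_\Gamma\big(b^j\varphi\,\p_\eta\varphi+jU^2\p_\eta\log b\big)=(j+1)\int_\Gamma\frac{U^2}r+\sum_\pm z_\pm^2\Phi_\pm(t_\pm)+o(1).$$
The second variation of \eqref{func} is nonnegative, and $B_\pm''\le\Phi_\pm$. So Lemma \ref{stab}, applied to $\Sigma_S\cap N_S$, gives
\begin{equation}\label{finiteS}
I(U)-2(j+1)\int_\Gamma\frac{U^2}r\ge\int\big(Sc^N_{b,j}+n(n-1)\big)U^2-o(1).
\end{equation}

Extend $\hat b$ to a positive function on $\Sigma$, and put
$$U_0=\hat b^{(j+2)/2},\quad P=Sc^\Sigma_{\hat b,j+1}+n(n-1),\quad P_\p=2(H^\Sigma_{\hat b,j+1}-H_0).$$
Then $P$ and $P_\p$ are $O(e^{-\sigma's})$, while $U_0^2\,d\mathrm{vol}$ is comparable to $e^{ms}dA\,dx\,ds$. For a smooth function $w$ on $\Sigma$ which equals constants $w_\pm$ far out on the ends, define
$$\cE(w)=\int_\Sigma U_0^2\big(c_{j+1}|\nabla w|^2+Pw^2\big)+\int_{\p\Sigma}U_0^2P_\p w^2 .$$
Transplant $U_0w$ to $\Sigma_S$. After changing $w$ by $O(e^{-\gamma S})$ on $S-1\le s\le S$, it is an admissible $U$, with $z_\pm=C_\pm^{-j/2}w_\pm$. Integrate by parts using \eqref{lin}. Since $c_{j+1}\p_\eta\log U_0=2(j+1)/r+O(e^{-\sigma'S})$ on $\Gamma$, the left side of \eqref{finiteS} converges to $\cE(w)$. Hence
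\begin{equation}\label{pos}
\cE(w)\ge\int_\Sigma U_0^2\big(Sc^N_{b,j}+n(n-1)\big)w^2 .
\end{equation}

\emph{The new weight.} Complete this space of functions in the norm given by $\|w\|^2=\int U_0^2|\nabla w|^2+w_+^2+w_-^2$. Hardy's inequality in the variable $s$ gives $\int_{\Sigma\cap E_\pm}U_0^2(w-w_\pm)^2\le C\|w\|^2$. As $\sigma'>m$, the form $\cE$ is a compact perturbation of $c_{j+1}\|\cdot\|^2$. It is positive definite by \eqref{pos} and (b), and hence coercive.

Let $\vartheta$ be a positive function equal to $e^{-\sigma's}$ on the ends. Let $w$ minimize
$$\cE(w)-2\int_\Sigma U_0^2\vartheta w-2w_+-2w_- .$$
Comparison with $|w|$ shows that $w\ge0$. The Euler--Lagrange equations are
$$-c_{j+1}U_0^{-2}\dv(U_0^2\nabla w)+Pw=\vartheta,\qquad c_{j+1}\p_\eta w+P_\p w=0\ \text{ on }\p\Sigma,$$
together with $c_{j+1}\int_{\{s=S\}}U_0^2\p_\eta w\to1$ on each end. By the maximum principle $w>0$.

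Hardy's inequality and elliptic estimates give $w\to w_\pm$. On the model end, the operator $r^2U_0^{-2}\dv(U_0^2\nabla\,\cdot\,)$ is $\cL+e^{-2s}\Delta_x$. So for small $\epsilon>0$ the function $e^{-\gamma s}(1+\epsilon r)$ is a barrier, and $w=w_\pm+O(e^{-\gamma s})$. The flux condition now says that $e^{ms}\int\p_sw\,r^kdA\,dx$ has a positive limit. Thus the mean of $w$ is eventually increasing, and $w_\pm>0$.

Put $b'=(U_0w)^{2/(j+2)}$. By \eqref{lin}, $Sc_{b',j+1}=-n(n-1)+\vartheta/w$ and $H_{b',j+1}=H_0$. We have just verified (c). If $i=1$, then (d) follows from Lemma \ref{cyl} applied to $w-w_\pm$, the sign being given by the flux. So $(\Sigma,b')$, with the restrictions of $\tau$ and $x^1,\dots,x^{i-1}$, is a configuration of rank $i-1$.
\end{proof}

\begin{proposition}
There is no configuration of rank $0$.
\end{proposition}

\begin{proof}
Suppose that $(N^3,g,b)$ is one, so that $j=k$. Take $S$ large, and multiply $b$ by a constant so that $C_+=e^{-S}$. Let $h_s$ be the weighted mean curvature of the level sets of $s$, in the direction of increasing $s$. By (d), on $\{s=S\}\subset E_+$ we have
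\begin{equation}\label{face}
\begin{split}
b\,h_s&=k\big(1+k\lambda_+e^{-mS}+O(e^{-\sigma S})\big)>k,\\
\int b^k&=\cA\big(1-k\lambda_+e^{-mS}+O(e^{-\sigma S})\big)<\cA .
\end{split}
\end{equation}
On $\{s=S\}\subset E_-$ we have $h_s>0$.

For $0\le\theta\le1$ define the continuous function
$$\Psi(\theta)=-\cA\Big(\theta^k+k\theta\int_\theta^1t^{k-2}dt\Big).$$
It satisfies
$$\Psi(0)=0,\quad\Psi(1)=-\cA,\quad\Psi'(1)=0,\quad\Psi-\theta\Psi'=-\cA\theta^k,\quad\Psi''=k\cA\theta^{k-2}.$$
Consider the sets $\Omega\subset N$ of finite perimeter which contain $E_-\cap\{s>S\}$ and miss $E_+\cap\{s>S\}$. We minimize
$$\cF(\Omega,\theta)=\int_{\p^*\Omega\setminus\p N}b^k+k\theta\int_{N_S\setminus\Omega}b^{k-1}+\Psi(\theta)$$
over both $\Omega$ and $\theta\in[0,1]$. A minimizer exists by compactness. Taking $\Omega\supset N_S$ and $\theta=1$, we see from \eqref{face} that the minimum is negative. So $\theta>0$.

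The vector field $b^k\nabla s/|\nabla s|$ is tangent to $\p N$ and has divergence $b^kh_s$. On a thin collar $\{S-\epsilon\le s\le S\}$, this divergence exceeds $k\theta b^{k-1}$ in $E_+$ and is positive in $E_-$. By the divergence theorem, a minimizing $\Omega$ misses the collar in $E_+$ and contains the collar in $E_-$. In particular $N_S\setminus\Omega$ has positive volume. Hence $\p_\theta\cF>0$ at $\theta=1$, and so $0<\theta<1$.

The relative boundary $\Sigma$ of $\Omega$ is thus a smooth compact surface, orthogonal to $\p N$, with $h=k\theta/b$. From $\p_\theta\cF=0$ we get
$$0>\cF=\int_\Sigma b^k+\Psi-\theta\Psi'=\int_\Sigma b^k-\cA\theta^k .$$
Take the second variation with normal speed $\varphi$ and $\dot\theta=\theta$, and then replace $b$ by $b/\theta$. This does not affect (b). We obtain $h=k/b$ and
\begin{equation}\label{joint}
\int_\Sigma b^k<\cA,\qquad Q(\varphi)+k\int_\Sigma b^{k-1}(\p_\nu\log b)\varphi^2-2k\int_\Sigma b^{k-1}\varphi+k\cA\ge0 .
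\end{equation}

The cycle $\p\Sigma$ is homologous in $\p N$ to the circle $\p D\times\{S\}\subset E_+$. So $\tau$ has nonzero degree on some boundary circle of $\Sigma$. By (b), this circle has length at least $\beta\sqrt{f(R)}$. We replace $\Sigma$ by the component containing it; \eqref{joint} remains true.

Let $u$ be given by Proposition \ref{two}, and choose $\varphi>0$ so that $U^2=b^k\varphi^2=u^{m+1}$. We have
$$\frac kb\,\p_\nu\log b-\frac12\big(h^2+k(\p_\nu\log b)^2\big)\le-\frac{k(k-1)}{2b^2}.$$
Add the two inequalities in \eqref{joint} and apply Lemma \ref{stab}. With $t=b/u$, the result is
$$0<\tfrac12I(U)-\int_\Sigma u^k\Big(\tfrac{k(k-1)}2t^{-2}+2k\,t^{(k-2)/2}+t^k\Big)+m\cA .$$
Apply $t^a\ge1+a\log t$ to each of the three terms in the bracket. The coefficient of $\log t$ is $-k(k-1)+k(k-2)+k=0$. So the bracket is at least $\frac{(k+1)(k+2)}2=\frac{m(m+1)}2$. Also $\frac12c_m|\nabla U|^2=\frac{m(m+1)}2u^{m-1}|\nabla u|^2$. Therefore
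$$0<J(u)+m\cA,$$
contrary to Proposition \ref{two}.
\end{proof}

This proves Theorem \ref{none}, and with it the inequality in Theorem \ref{main}.

\section{Rigidity}\label{rigid}

Suppose now that $E(V)=0$ for a positive $V$. We first show that the scalar curvature is constant. If it is not, then $Sc_g>-n(n-1)$ on some closed ball $B$. Let $G$ be a smooth convex function which vanishes exactly on $(-\infty,\frac12]$. Then $tG'-G\ge\frac12G'\ge0$. Put
$$w_0=\phi\cosh^{-\sigma_0}\rho,\qquad v_0=(r^{-n}+r^{-n-\delta})\cosh^{-q}\rho ,$$
with $\phi$ and $\sigma_0$ as in Section \ref{compact}. For large $r$ we have $\Delta_gw_0\le nw_0$ and $\Delta_gv_0\ge nv_0$. By convexity, $v=w_0G(v_0/w_0)$ satisfies $\Delta_gv\ge nv$ there. It is supported over a bounded subset of $\HH^m$. Moreover $v=r^{-n}v_\infty+O_2(r^{-n-\delta})$, with $v_\infty\ge0$ and $v_\infty\not\equiv0$. Cut $v$ off for smaller $r$, so that $\Delta_gv\ge nv$ holds outside a compact set $K$.

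On a connected smooth bounded domain containing $K\cup B$, solve $(-\Delta_g+n)v_1=\chi_B$ with zero boundary values, where $\chi_B\ge0$ is a bump function on $B$. For large $\Lambda$, the compactly supported function $v_2=G(\Lambda v_1)$ satisfies $\Delta_gv_2\ge nv_2$ outside $B$, strictly on the closure of $K\setminus B$. Adding a large multiple of $v_2$ to $v$, we arrange that $\Delta_gv\ge nv$ outside $B$. By \eqref{conf}, the metric $(1-\epsilon v)^{4/(n-2)}g$ has $Sc\ge-n(n-1)$ for small $\epsilon>0$. It satisfies Definition \ref{asymp} and has $E(V)<0$, which is impossible. So $Sc_g\equiv-n(n-1)$.

Next, Corvino \cite[Theorem 1]{C} showed that if a smooth bounded domain carries no nontrivial static potential, then every small compactly supported change of its scalar curvature is realized by a change of the metric within that domain. Such a change would keep $E(V)=0$ and could make $Sc>-n(n-1)$ somewhere. By the preceding argument, every such domain therefore carries a static potential. Static potentials on a connected domain form a finite dimensional space and are determined by their $1$-jet at a point. So there is one on all of $M$, and $g$ is static.

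Finally suppose that $g=\hat g$ on an open set. Static metrics are real analytic, including across the zero set of the potential \cite{Ch}. The soliton is analytic, complete and simply connected, and $M$ is complete. So the local isometry extends to a Riemannian covering $X\to M$ \cite[Theorem VI.6.3]{KN}. The end of $M$ has a simply connected neighborhood $S^{n-1}\times[0,\infty)$, so $X$ has as many ends as the covering has sheets. Since $X\cong\RR^n$ has one end, the covering is an isometry. This completes the proof of Theorem \ref{main}.

\end{document}
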